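\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\fo{\mathfrak{o}}
\newcommand\fO{\mathfrak{O}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fP{\mathfrak{P}}
\newcommand\fx{\mathfrak{x}}
\newcommand\fz{\mathfrak{z}}
\newcommand\bu{\mathbf{u}}
\newcommand\bv{\mathbf{v}}
\newcommand\bx{\mathbf{x}}
\newcommand\bn{\mathbf{n}}
\newcommand\bN{\mathbf{N}}
\newcommand\bl{\boldsymbol{\ell}}
\newcommand\cl[1]{\mathcal{#1}}
\newcommand\N{\mathrm{N}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\ve{\varepsilon}
\renewcommand\phi{\varphi}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
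\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Quartic polynomials represented by norm forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field and let $P(t)\in k[t]$ be any non-zero polynomial
of degree at most four. Let $K/k$ be an extension of degree $n$ with Galois
group $S_n$ or $A_n$. We establish the Hasse principle and weak approximation
for
\[P(t)=\bN_{K/k}(\bx)\neq 0,\]
once $n$ exceeds a constant depending only on $[k:\QQ]$. The main step is to
show that a positive proportion of the sifted values of a binary quartic form
have all their prime factors well below the square root.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $k$ be a number field and write $\Omega_k$ for its set of places. A smooth
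variety over $k$ satisfies the Hasse principle if it has a $k$-point as soon as
it has a $k_\nu$-point for each $\nu\in\Omega_k$. It satisfies weak
approximation if its $k$-points are then dense in the product of the sets of
local points. We study these properties for
\begin{equation}\label{PN}
P(t)=\bN_{K/k}(x_1,\dots,x_n)\neq 0.
\end{equation}
Here $P(t)\in k[t]$, and $\bN_{K/k}$ is the norm form attached to a basis of an
extension $K/k$ of degree $n$. By the Galois group of $K/k$ we shall mean that
of its normal closure, viewed as a subgroup of $S_n$. A conjecture of
Colliot-Th\'el\`ene \cite{CT} predicts that any failure of either property is
due to the Brauer--Manin obstruction on a smooth projective model.

When $P$ is constant we have a torsor under a torus. Both properties then hold
if $n$ is prime (Bartels \cite{Ba}, and Colliot-Th\'el\`ene and Sansuc
\cite[Proposition 9.1]{CTS}), if the Galois group is $S_n$
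(Kunyavski\u{\i} and Voskresenski\u{\i}, see \cite{Vo}), or if it is $A_n$ with
$n\ge5$ (Macedo \cite{Ma}).

For non-constant $P$ the difficulty grows quickly with the degrees of the
irreducible factors. Suppose that $k=\QQ$. If all the factors are linear then
the conjecture holds for every $K$, by work of Browning and Matthiesen
\cite{BM}, which extends the case of two roots treated by Heath-Brown and
Skorobogatov \cite{HBS}. Browning and Heath-Brown \cite{BHB} handled an
irreducible quadratic, with $K$ a quartic field containing its roots, and
Derenthal, Smeets and Wei \cite{DSW} extended this result by descent. For cyclic
$K$, Achenjang and Woo \cite{AW} have recently treated the product of a definite
quadratic and any number of linear polynomials.

For cubic $P$ the case $n=3$ is due to Colliot-Th\'el\`ene and Salberger
\cite{CTSal}. Irving \cite{Ir} brought sieve methods to the problem, and proved
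the Hasse principle for irreducible cubics and fields such as
$\QQ(\sqrt[n]{2})$ with $n\ge7$ prime. His approach was developed by Shute
\cite{Sh}, who obtained the Hasse principle over $\QQ$ in two situations, with
$n$ large in terms of $\deg P$. In the first, the factors of $P$ have degree at
most two and the Galois group may be $S_n$. In the second, cubic factors are
allowed and $K$ is of the kind considered by Irving.

If $P$ is an irreducible quartic and $n=2$ then \eqref{PN} is a Ch\^atelet
surface, for which the conjecture was proved in 1987 by Colliot-Th\'el\`ene,
Sansuc and Swinnerton-Dyer \cite{CTSSD}. Leaving aside special constructions in
which $K$ is tied to the roots of $P$, we know of no unconditional result for a
given irreducible quartic and $n\ge3$. There are results of arbitrary degree for
random polynomials, by Skorobogatov and Sofos \cite{SS} and by Browning, Sofos
and Ter\"av\"ainen \cite{BST}, but these give no information about an individual
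$P$.

Our purpose is to treat every quartic polynomial, over every number field, when
$K$ is a generic extension of large degree. We can include further factors of
small degree at no extra cost. Let us call a non-zero polynomial, or binary
form, \emph{admissible} if its distinct irreducible factors over $k$ have degree
at most $2$, with at most one exception, which has degree $3$ or $4$. Thus every
non-zero polynomial of degree at most $4$ is admissible, and so is every
reducible quintic.

\begin{theorem}\label{t:main}
Let $k$ be a number field and let $P(t)\in k[t]$ be admissible. There is a
constant $n_0$, depending only on $[k:\QQ]$ and $\deg P$, with the following
property. Let $K/k$ be an extension of degree $n\ge n_0$. Suppose either that
its Galois group is $S_n$ or $A_n$, or that $n$ is prime and
$K=k(\sqrt[n]{a})$ for some $a\in k$. Then \eqref{PN} satisfies the Hasse
principle and weak approximation.
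\end{theorem}

Only two features of $K$ enter the proof. One is that the Hasse principle and
weak approximation hold for constant $P$. The other is that
\[
\kappa(K/k):=\frac{\#\{\sigma\in G:\ \text{the cycle lengths of $\sigma$ have a
common factor greater than $1$}\}}{\#G}
\]
is small in terms of $[k:\QQ]$ and $\deg P$, where $G$ is the Galois group. This
is also the quantity that governs Shute's work. The theorem holds for every $K$
with these two features. It does not settle the conjecture for quartic $P$ and
arbitrary $K$, since $\kappa(K/k)\ge\frac12$ for any non-trivial Galois
extension, for example. The constant $n_0$ could be computed, but would be very
large. We obtain nothing for irreducible factors of degree five or more.

The argument also applies to general fibrations. Let $f:\cl V\to\PP^1_k$ be a
morphism with geometrically integral generic fibre, where $\cl V$ is smooth,
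projective and geometrically integral. For a closed point $b\in\PP^1_k$, let
$\kappa_b$ be the Haar measure of the set of elements of $\Gal(\bar k/k(b))$
which fix no component of multiplicity one in the geometric fibre above $b$.
These numbers occur in the work of Loughran and Smeets \cite{LS}, and
$\kappa_b=0$ if the fibre is split.

\begin{theorem}\label{t:fib}
Suppose that the points $b$ with $\kappa_b>0$ are zeros of an admissible binary
form of degree $D$, and that $\sum_b\kappa_b$ is at most a certain positive
constant, depending only on $[k:\QQ]$ and $D$. If all but finitely many fibres
above $\PP^1(k)$ satisfy the Hasse principle and weak approximation, then so
does $\cl V$.
\end{theorem}

The new feature here is that a non-split fibre may lie over a point of degree
four without being split by a quadratic extension. We refer to Harpaz and
Wittenberg \cite{HW}, and to Harpaz, Wei and Wittenberg \cite{HWW}, for the
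general fibration problem.

Both theorems come from a statement about the prime factors of binary forms. Let
$\fo$ be the ring of integers of $k$, and let $\N$ denote the absolute norm of
an ideal. The upper density of a set $\cl P$ of prime ideals of $\fo$ is
\[
\limsup_{x\to\infty}\frac{\log x}{x}\,\#\{\fp\in\cl P:\N\fp\le x\}.
\]

\begin{theorem}\label{t:sieve}
For any $g,D\in\NN$ there are constants $\kappa_0,\ve>0$ with the following
property. Let $[k:\QQ]=g$, and let $F\in\fo[v_1,v_2]$ be a non-constant
admissible form of degree at most $D$, with $F(1,0)=1$. Let $\varrho(\fp)$ be
the number of zeros of $F$ in $(\fo/\fp)^2$. Let $M\in\NN$ and
$\bv_0\in\fo^2$, and let $\cl R\subset(k\otimes\RR)^2$ be non-empty and open.
Suppose that $\cl P$ is a set of prime ideals not dividing $M$, of upper density
at most $\kappa_0$. Then for all large $X$ there are
\[
\gg X^{2g}\prod_{\fp\in\cl P,\ \N\fp\le X}
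\left(1-\frac{\varrho(\fp)}{\N\fp^2}\right)
\]
vectors $\bv\in\fo^2\cap X\cl R$ with $\bv\equiv\bv_0\pmod M$, such that
$F(\bv)\ne0$ and every prime ideal $\fp\mid F(\bv)$ satisfies
\[
\fp\notin\cl P\quad\text{and}\quad \N\fp\le X^{g(2-\ve)}.
\]
\end{theorem}

This appears to be new even when $k=\QQ$ and $\cl P$ is empty. It then says that
an irreducible binary quartic form has no prime factor above $X^{2-\ve}$ at a
positive proportion of the points of height $X$. Balog, Blomer, Dartyge and
Tenenbaum \cite{BBDT} proved this with $X^{2+\ve}$ in place of $X^{2-\ve}$.

Let us explain why it is crucial to pass below the exponent $2$, taking
$k=\QQ$ and $F$ an irreducible quartic. There are about $X^2$ vectors $\bv$, and
the values $F(\bv)$ have level of distribution $X^{2-o(1)}$, as in the work of
Daniel \cite{Da}. A sieve therefore gives us no control over whether a prime
factor exceeding $X^2$ belongs to $\cl P$. When $K$ is quadratic a reciprocity
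law disposes of this last prime, but for a generic field no such law is
available. We must therefore find sifted values which have no such factor. Now
$F(\bv)$ has order $X^4$, so that $X^2$ is exactly the square root. The level of
distribution alone does not exclude the possibility that nearly all the sifted
values have a prime factor of size $X^{2+o(1)}$. On the other hand, an argument
in the style of Chebyshev shows that this is the only possibility we need to
exclude.

To exclude it we must count divisors of $F(\bv)$ of size about $X^2$, with a
power saving. For the single form $v_1^4+v_2^4$ over $\QQ$ such a count was
recently obtained by Leung and Pandey \cite{LP}, using a two-dimensional delta
method and Rankin--Selberg $L$-functions. We follow them in factorising in the
quartic field and applying Poisson summation to both factors, and we meet the
same complete sums, which count roots of cubic congruences. The rest of our
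treatment is different. We never evaluate a main term, and show only that the
density of divisors is unaffected by a change of scale. For the difference of
two scales the relevant exponential sum has square-root cancellation at every
point. This allows us to use a two-dimensional form of Jutila's circle method
\cite{Ju}, in which the moduli may be chosen freely. As in the work of Munshi
\cite{Mu} on shifted convolutions, we take them to be products of two primes.
The large sieve then gives the required saving, for every quartic form and over
every number field.

Theorems \ref{t:main} and \ref{t:fib} are deduced in \S~\ref{s:ded}, and
\S~\ref{s:prelim} contains the standard sieve estimates that we need. The
comparison of scales occupies \S~\ref{s:div}. We apply it in \S~\ref{s:mid} to
show that prime factors near the square root are uncommon, and we complete the
proof of Theorem \ref{t:sieve} in \S~\ref{s:end}.

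\section{Deduction of Theorems \ref{t:main} and \ref{t:fib}}\label{s:ded}

It is convenient to express what we need from Theorem \ref{t:sieve} in terms of
the projective line.

\begin{lemma}\label{l:line}
Let $\cl Z\subset\PP^1_k$ be the zero locus of a non-constant admissible form of
degree at most $D$, and let $\cl P$ have upper density at most $\kappa_0(g,D)$.
Then there is a finite set $S_0\subset\Omega_k$ for which the following holds.
Suppose that $S\supseteq S_0$ is finite, and that $t_\nu\in\PP^1(k_\nu)$ is
given for each $\nu\in S$. Then there are points $t\in\PP^1(k)$ outside
$\cl Z$, arbitrarily close to all the $t_\nu$, whose reduction modulo $\fp$
avoids that of $\cl Z$ for every $\fp\in\cl P\setminus S$.
\end{lemma}

To see this we move a rational point outside $\cl Z$ to $(1:0)$, and rescale the
affine coordinate so that the points of $\cl Z$ become algebraic integers. Then
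$\cl Z$ is defined by a form $F$ as in Theorem \ref{t:sieve}. Let $S_0$ consist
of the infinite places and the primes at which this change of coordinates is not
in $\mathrm{GL}_2(\fo_\fp)$. Let $M$ be a high power of the product of the
rational primes lying below $S$. We choose $\bv_0$ to approximate a primitive
vector representing $t_\nu$ at each finite $\nu\in S$, and to approximate
$(1,0)$ at the other primes dividing $M$. Finally we let $\cl R$ be a small
neighbourhood of a vector representing $(t_\nu)_{\nu\mid\infty}$. We apply
Theorem \ref{t:sieve}, after removing the divisors of $M$ from $\cl P$. No
$\fp\in\cl P\setminus S$ then divides $F(\bv)$, and $t=(v_1:v_2)$ has the
properties required in Lemma \ref{l:line}.

\bigskip

For Theorem \ref{t:main} we let $\cl Z$ consist of $\infty$ and the roots of
$P$, so that we may take $D=1+\deg P$. Let $\cl P$ be the set of primes $\fp$,
unramified in $K$, for which the residue degrees of the primes of $K$ above
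$\fp$ have a common factor greater than $1$. By Chebotarev's theorem it has
density $\kappa(K/k)$. Assume for the moment that this is at most $\kappa_0$.

Suppose that we have solutions $(t_\nu,\bx_\nu)$ of \eqref{PN} at all places, and
that we wish to approximate them for $\nu$ in a finite set $S$. We enlarge $S$ so
that it contains $S_0$ and the primes ramified in $K$, and so that $P$ has
$S$-integral coefficients, the leading one being an $S$-unit. Take $t$ as in
Lemma \ref{l:line}, and consider the equation
\begin{equation}\label{fibre}
\bN_{K/k}(\bx)=P(t).
\end{equation}
For $\nu\in S$ it has a solution close to $\bx_\nu$, by the implicit function
theorem. If $\fp\in\cl P\setminus S$ then $P(t)$ is a unit at $\fp$, and hence is
a local norm, since $\fp$ is unramified. If $\fp\notin\cl P\cup S$ then the local
norm group contains the units and an element of valuation one, and so is all of
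$k_\fp^\times$. Thus \eqref{fibre} is everywhere locally soluble. The results for
constant polynomials quoted in \S~\ref{intro} now provide a global solution close
to $\bx_\nu$ for each $\nu\in S$.

It remains to check that $\kappa(K/k)\to0$ as $n\to\infty$, for the fields in the
theorem. Let $l$ be a prime factor of $n$. The proportion of elements of $S_n$
whose cycle lengths are all divisible by $l$ is the coefficient of $x^n$ in
$(1-x^l)^{-1/l}$. This is
\[
\frac1l\prod_{j=2}^{n/l}\left(1-\frac{1-1/l}{j}\right)
\le\frac1l\exp\Big(-\frac12\sum_{j=2}^{n/l}\frac1j\Big)
\le\frac1l\left(\frac{2l}{n}\right)^{1/2}\le n^{-1/2}.
\]
Hence $\kappa(K/k)\ll n^{-1/2}\log n$ for both $S_n$ and $A_n$. If $n$ is prime
and $K=k(\sqrt[n]a)$, then $G$ is a group of affine transformations of
$\ZZ/n\ZZ$ of order at least $n(n-1)/g$. Only the $n-1$ non-trivial translations
lack a fixed point, and so $\kappa(K/k)\le g/n$. This proves Theorem
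\ref{t:main}.

\bigskip

For Theorem \ref{t:fib} we let $\cl Z$ be the zero locus of the given form. Call
a prime of $k(b)$ \emph{bad} if it has residue degree one over $k$, and its
Frobenius element fixes no component of multiplicity one in the geometric fibre
above $b$. Here we ignore the finitely many primes that ramify in the field of
definition of these components. There are no bad primes if $\kappa_b=0$. Let
$\cl P$ be the set of primes of $k$ lying below a bad prime. Its upper density is
at most $\sum_b\kappa_b$, which we assume to be at most $\kappa_0(g,D)$.

We are given local points on $\cl V$ at the places in a finite set $S$. As usual
in the fibration method (see \cite{Sk} and \cite{LS}), we enlarge $S$ so that $f$
spreads out to a flat projective morphism over the ring of $S$-integers, with the
following properties. The closures of the points with singular fibre are disjoint
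and \'etale over this ring. Away from them the fibres are smooth and
geometrically integral. Along them the geometric components, their multiplicities
and the Galois action are preserved by reduction. Lastly, by the Lang--Weil
estimate and Hensel's lemma, a fibre has a $k_\fp$-point for $\fp\notin S$
whenever its reduction has a geometrically irreducible component of multiplicity
one.

We move the local points slightly, so that they avoid the singular fibres and the
finitely many fibres excluded in the theorem. We then apply Lemma \ref{l:line} to
their images $t_\nu$. The fibre above the resulting point $t$ has local points
near the given ones. If $\fp\notin S$, its reduction could only lack a component
of the above kind if $t$ met some $b\in\cl Z$ at a bad prime above $\fp$, and this
has been ruled out. The fibre is therefore everywhere locally soluble, and
Theorem \ref{t:fib} follows from our hypothesis on the fibres.

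\section{Preliminaries for Theorem \ref{t:sieve}}\label{s:prelim}

From now on $X$ tends to infinity, and we put
\[
H=X^g.
\]
Implied constants, and terms $o(1)$, may depend on $k,F,\cl P,M,\bv_0$ and
$\cl R$, on any fixed exponents, and on the smooth weights that we introduce. In
contrast, it is essential that the constants $\ve$ and $\kappa_0$ that we finally
choose depend on $g$ and $D$ alone. The letter $p$ is reserved for rational
primes.

For a number field $E$ we set $E_\infty=E\otimes\RR$. If $x\in E_\infty$, we
write $|x|$ for the largest absolute value of its images under the embeddings of
$E$, and we put $\N_E(x)=|N_{E/\QQ}(x)|$ and
$\psi_E(x)=\exp(2\pi i\Tr_{E/\QQ}(x))$. Fourier transforms are taken with the
kernel $\psi_E(-xy)$ and the self-dual measure. The dual $\fa^\vee$ of a
fractional ideal $\fa$ is the product of $\fa^{-1}$ and the inverse different. We
shall make repeated use of the bound
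\begin{equation}\label{short}
|x|\ge(\N\fa)^{1/[E:\QQ]},\qquad(0\ne x\in\fa).
\end{equation}

Fix a smooth function $w\ge0$, not identically zero, whose support is a compact
subset of $\cl R$ on which $F$ takes values in $k_\infty^\times$. In particular
$w(\mathbf 0)=0$. For any $\cl C\subseteq\fo^2$ we write
\[
A(\cl C)=\sum_{\substack{\bv\in\cl C\\ \bv\equiv\bv_0\ (\mathrm{mod}\ M)}}
w(\bv/X),
\qquad\text{and we put}\qquad
\cl X=\frac{H^2\int w}{\vol(k_\infty^2/M\fo^2)}.
\]
If $\cl C$ is defined by congruences, we let $\mu(\cl C)$ be the proportion of the
vectors $\bv\equiv\bv_0\pmod M$ that lie in $\cl C$. The expected value of
$A(\cl C)$ is then $\cl X\mu(\cl C)$. Conditions at different rational primes are
independent with respect to $\mu$.

Let $\cl U_p$ be the set of $\bv$ for which $F(\bv)$ is divisible by some
$\fp\in\cl P$ above $p$. Since $F(1,0)=1$, and $\cl U_p$ is empty for $p\mid M$,
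we have $\mu(\cl U_p)<1$ and $\mu(\cl U_p)\le gD/p$. For $2\le z\le X$ we define
\begin{equation}\label{defN}
\cl S(z)=\fo^2\setminus\bigcup_{p<z}\cl U_p,\qquad
\cl N(z)=\cl X\prod_{p<z}(1-\mu(\cl U_p))\gg\frac{H^2}{(\log X)^{gD}}.
\end{equation}
We shall use the fundamental lemma of the sieve in the following shape.

\begin{lemma}\label{l:fund}
For any $B\ge1$ and $0<\ve\le1$ there is an $s=s(B,\ve)\ge1$ with the following
property. Suppose that a finite set carries non-negative weights, and has subsets
$\cl A_p$. For square-free $d$, let the weight of $\bigcap_{p\mid d}\cl A_p$ be
$\gamma(d)\cl Y+R_d$, where $\cl Y\ge0$ and $\gamma$ is multiplicative, with
\[
0\le\gamma(p)\le\min\{1-C^{-1},\ Bp^{-1}+Cp^{-3/2}\}
\]
for some $C\ge1$. If $z$ is large enough in terms of $B$ and $C$, then the weight
of the complement of $\bigcup_{p<z}\cl A_p$ differs from
$\cl Y\prod_{p<z}(1-\gamma(p))$ by at most
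\[
\ve\,\cl Y\prod_{p<z}(1-\gamma(p))+\sum_{d\le z^s}|R_d|.
\]
Here $d$ runs over square-free products of primes less than $z$.
\end{lemma}

The point to note is that $s$ is independent of $C$. For $p>p_0(B,C)$ we have
$\gamma(p)\le2B/p\le\frac12$, so that these primes satisfy the dimension
hypothesis of \cite[Fundamental Lemma 6.3]{IK} with constants depending only on
$B$. We use the weights provided by that result for these primes, and the
M\"obius function for the primes $p\le p_0$. This multiplies the level by
$\prod_{p\le p_0}p$, which is at most $z$, and the lemma follows.

\bigskip

Each irreducible factor of $F$ may be taken to be $N_{E/k}(L(\bv))$, where
\[
L(\bv)=v_1-\theta v_2
\]
for an algebraic integer $\theta$, and $E=k(\theta)$ has degree at most $4$ over
$k$. Let $\fO$ be the ring of integers of $E$. For a non-zero ideal
$\fx\subseteq\fO$ we consider the $\fo$-module
\[
\Gamma_\fx=\{\bv\in\fo^2:L(\bv)\in\fx\}.
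\]
Its index in $\fo^2$ is the order of the image of $\fo+\fo\theta$ in $\fO/\fx$.
This image contains $\fo/(\fx\cap\fo)$, and so
\begin{equation}\label{index}
(\N\fx)^{1/4}\le[\fo^2:\Gamma_\fx]\le\N\fx.
\end{equation}
If the image has order $p$ then it is the subring $\ZZ/p\ZZ$, and so it contains
the image of $\fo[\theta]$. It follows that for $p\nmid M[\fO:\fo[\theta]]$ we
have
\begin{equation}\label{dens}
\mu(\Gamma_\fx)=p^{-1}\ \text{ if }\N\fx=p,\qquad
\mu(\Gamma_\fx)\le p^{-2}\ \text{ if }\N\fx=p^j\text{ with }j\ge2.
\end{equation}

The next result is a number field version of the level of distribution estimate
in \cite{Da}.

\begin{lemma}\label{l:level}
Let $e=\min\{[E:k],2\}$ and fix $\ve$ with $0<\ve\le\frac1{10}$. If $\cl C$ is a
residue class modulo $d\in\NN$, with $d\le X^{\ve/8}$, then
\[
\sum_{\N\fx\le H^{e-\ve}}
\big|A(\cl C\cap\Gamma_\fx)-\cl X\mu(\cl C\cap\Gamma_\fx)\big|\ll H^{2-\ve/2}.
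\]
\end{lemma}

Let $\lambda_1\le\dots\le\lambda_{2g}$ be the successive minima of $\Gamma_\fx$.
On multiplying a shortest vector by an integral basis of $\fo$ we see that
$\lambda_g\ll\lambda_1$. Among $g+1$ vectors independent over $\QQ$ there are two
which are independent over $k$, and so $\lambda_{2g}\ll\lambda_{g+1}$ in the same
way. Minkowski's theorem therefore gives
\[
(\lambda_1\lambda_{2g})^g\asymp[\fo^2:\Gamma_\fx]\le H^{e-\ve}.
\]
The sum $A(\cl C\cap\Gamma_\fx)$ is either empty, in which case
$\mu(\cl C\cap\Gamma_\fx)=0$, or runs over a coset of a lattice containing
$dM\Gamma_\fx$. If $\lambda_{2g}\le X^{1-\ve/5}$, the non-zero vectors in the dual
of this lattice have length $\gg X^{-1+\ve/20}$. By Poisson summation the summand
in the lemma is then smaller than any fixed power of $X$.

For the remaining ideals we have $\lambda_1\ll X^{e-1-4\ve/5}$, which forces
$e=2$. Both $A(\cl C\cap\Gamma_\fx)$ and $\cl X\mu(\cl C\cap\Gamma_\fx)$ are then
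\[
\ll\prod_{j\le2g}(1+X/\lambda_j)\ll H^{1+\ve/5}\lambda_1^{-g}.
\]
Since $\theta\notin k$, we have $L(\bu)\ne0$ for every non-zero $\bu\in\fo^2$. By
the divisor bound, a given $\bu$ with $|\bu|\le X$ is thus a shortest vector of
$\Gamma_\fx$ for only $O(H^{\ve/10})$ ideals $\fx$. The total contribution is
\[
\ll H^{1+3\ve/10}\sum_{0<|\bu|\ll X^{1-4\ve/5}}|\bu|^{-g}\ll H^{2-\ve/2},
\]
and Lemma \ref{l:level} follows.

\section{Divisors near the square root}\label{s:div}

In this section and the next we suppose that $[E:k]=4$. When $\N\fx$ is close to
$H^2$ the sum $A(\Gamma_\fx)$ typically has a bounded number of terms, so that
Lemma \ref{l:level} cannot be extended. The following estimate will take its
place.

\begin{lemma}\label{l:key}
Let $h$ be a fixed smooth function of compact support in $(0,\infty)$, with
$\int_0^\infty h(u)u^{-1}\dd u=0$. Let $\cl C$ be a residue class modulo
$d\le X^{1/1000}$, and let $\fd$ be an ideal dividing $d\fO$. Then
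\[
\sum_{\fx\subseteq\fd}h\left(\frac{\N\fx}{T}\right)A(\cl C\cap\Gamma_\fx)
\ll H^{2-1/100},
\]
uniformly for $H^{2-1/100}\le T\le H^{2+1/100}$.
\end{lemma}

We begin by passing from ideals to elements. It is enough to consider the ideals
$\fx$ in the class of a fixed integral ideal $\fb$. These take the form $x\fb$
with $x\in\fd\fb^{-1}$, where $x$ is determined up to a unit. Moreover
$L(\bv)\in\fx$ if and only if $L(\bv)=xy$ for some $y\in\fb$. By Dirichlet's unit
theorem there is a smooth function $\phi_0$ of compact support on the group
$\{x\in E_\infty:\N_E(x)=1\}$, whose translates by $\fO^\times$ sum to $1$. Put
\[
\phi(x)=h\big(\N_E(x)\N\fb\big)\,\phi_0\big(x/\N_E(x)^{1/4g}\big),\qquad
Y=T^{1/4g},\qquad Y'=X/Y.
\]
Then the sum of $\phi(x/Y)$ over all $x$ with $x\fb=\fx$ is $h(\N\fx/T)$. The
function $\phi$ has compact support in $E_\infty^\times$, and the hypothesis on
$h$ shows that
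\begin{equation}\label{zero}
\int_{E_\infty}\phi_1(x)\dd x=0,\qquad\text{where }\phi_1=\phi/\N_E.
\end{equation}
Choose $W\in C_c^\infty(E_\infty)$ with $W(L(\bv))=w(\bv)$ for all
$\bv\in k_\infty^2$, and set
\[
\Phi(x,y)=\phi(x)W(xy).
\]
This is a smooth function of compact support on $E_\infty^2$, and
\begin{equation}\label{axes}
\Phi(x,0)=\Phi(0,y)=0.
\end{equation}

Let $V=k+k\theta$, and put $m=dM[\fO:\fo[\theta]]$, so that $m\ll X^{1/1000}$. If
the congruence conditions on $\bv$ are compatible, they confine $L(\bv)$ to a
coset of a subgroup of $V\cap\fO$ containing $m(V\cap\fO)$. The characteristic
function of this coset is an average of characters of $(V\cap\fO)/m(V\cap\fO)$,
each multiplied by a constant of modulus one. Since this group embeds in
$\fO/m\fO$, each character has the form $\psi_E(\beta\,\cdot)$ with
$\beta\in m^{-1}\fO^\vee$. We fix such a $\beta$.

Next we need equations for $V$. Write $\tr=\Tr_{E/k}$, let $\delta$ be the value
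at $\theta$ of the derivative of its minimal polynomial over $k$, and put
\[
\omega(\bu)=N_{E/k}(\delta)\,\delta^{-1}(u_1-\theta u_2).
\]
Thus $\omega(\fo^2)\subseteq\fO$. Define a surjective $k$-linear map
$\bl:E\to k^2$ by
\[
\bu\cdot\bl(x)=\tr(\omega(\bu)x).
\]
Euler's formula $\tr(\theta^j/\delta)=0$, for $0\le j\le2$, shows that the kernel
of $\bl$ contains $V$, and so equals $V$. For $\bn\in\fo^2$ we now set
\[
r(\bn)=\sum_{\substack{x\in\fd\fb^{-1},\ y\in\fb\\ \bl(xy)=\bn}}
\Phi\left(\frac xY,\frac y{Y'}\right)\psi_E(\beta xy).
\]
This vanishes unless $|\bn|\ll X$. To prove Lemma \ref{l:key} it suffices to show
that
\begin{equation}\label{goal}
r(\mathbf 0)\ll H^{2-1/100}.
\end{equation}

\bigskip

Our first step is to bound $r(\bn)$ in mean square, and it is here that
\eqref{zero} is used. For $\alpha\in E_\infty$ let
\[
S(\alpha)=\sum_{x\in\fd\fb^{-1}}\sum_{y\in\fb}
\phi(x/Y)W(xy/X)\psi_E(\alpha xy).
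\]
We apply Poisson summation in $y$, with dual variable $y'\in\fb^\vee$, and collect
the terms according to the value of $\tau=y'/x$. This produces
\[
S(\alpha)=\frac{H^4}{T\vol(E_\infty/\fb)}\sum_{\tau\in E}
b(\tau)\,\widehat W\big(X(\tau-\alpha)\big),
\qquad
b(\tau)=\sum_{x\in\fa_\tau}\phi_1(x/Y),
\]
where $\fa_\tau$ is the fractional ideal of those $x\in\fd\fb^{-1}$ for which
$\tau x\in\fb^\vee$.

We claim that $b(\tau)\ll1$. Put $\lambda=(\N\fa_\tau)^{1/4g}/Y$. The lattice
$Y^{-1}\fa_\tau$ has covolume $\asymp\lambda^{4g}$. By \eqref{short} its points are
at least $\lambda$ apart, and the points of its dual are $\gg\lambda^{-1}$ apart.
If $\lambda\ge1$ then $b(\tau)$ has $O(1)$ non-zero terms. If $\lambda<1$ we use
Poisson summation again. The zero frequency vanishes by \eqref{zero}, and the rest
contribute $O(\lambda^{-4g}\cdot\lambda^{4g+1})$. This proves the claim.

Suppose that $\tau_1\ne\tau_2$ and $b(\tau_1)b(\tau_2)\ne0$. Then
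$\tau_j=y_j'/x_j$ with $|x_j|\ll Y$, and $x_1x_2(\tau_1-\tau_2)$ is a non-zero
element of the fixed lattice $\fb^{-1}\fb^\vee$. Hence
$|\tau_1-\tau_2|\gg Y^{-2}$, and we deduce that
\[
S(\alpha)\ll\frac{H^4}{T}\left(1+\Big(\frac{Y^2}{X}\Big)^{4g}\right)
=\frac{H^4}{T}+T\ll H^{2+1/100},
\]
uniformly in $\alpha$. Now
$\sum_\bn r(\bn)\psi_k(\bu\cdot\bn)=S(\beta+\omega(\bu))$ for all
$\bu\in k_\infty^2$, and so Parseval's identity leads to the following bound.

\begin{lemma}\label{l:L2}
We have $\sum_{\bn\in\fo^2}|r(\bn)|^2\ll H^{4+1/50}$.
\end{lemma}

This narrowly fails to give \eqref{goal}. However, it means that we need only a
crude approximation to the condition $\bn=\mathbf 0$. Put
\[
Q_1=X^{9/54},\qquad Q_2=X^{28/54},\qquad Q=Q_1Q_2,
\]
so that $Q^{3g}=H^{2+1/18}$. By the prime ideal theorem for the principal class,
together with the unit theorem, there are sets $\cl Q_1,\cl Q_2\subset\fo$ with
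\[
Q_j^g/\log X\ll\#\cl Q_j\ll Q_j^g,
\]
whose elements $\pi$ generate distinct prime ideals, and such that $\pi/Q_j$ lies
in a fixed compact subset of $k_\infty^\times$ for $\pi\in\cl Q_j$. When $X$ is
large all these primes are coprime to $m$, $\fb$, $\delta$ and the discriminant of
$E$. Our moduli will be the products $q=\pi_1\pi_2$ with $\pi_j\in\cl Q_j$.

Let $q$ be such a product, or one of its two factors. Then
$\psi_q(a)=\psi_k(a/q)$ is a primitive additive character of $\fo/q\fo$. We extend
it, by reduction modulo $q$, to all $a\in k$ that are integral at the primes
dividing $q$. The formula $\psi_q(a)=\psi_k(a/q)$ remains valid for
$a\in\fo^\vee$. Let $U_q$ be the set of $\bu\in(\fo/q\fo)^2$ for which
$\omega(\bu)$ is invertible modulo $q\fO$. This set is stable under multiplication
by $(\fo/q\fo)^\times$. For a prime $\pi$, it is obtained from $(\fo/\pi\fo)^2$ by
deleting the origin and at most four lines through the origin. We define
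\[
c_q(\bn)=\sum_{\bu\in U_q}\psi_q(\bu\cdot\bn),\qquad
\cl L_j=\sum_{\pi\in\cl Q_j}\#U_\pi\gg\frac{Q_j^{3g}}{\log X},\qquad
\Delta_j(\bn)=\frac1{\cl L_j}\sum_{\pi\in\cl Q_j}c_\pi(\bn).
\]
The Chinese remainder theorem gives $c_{\pi_1\pi_2}=c_{\pi_1}c_{\pi_2}$, whence
\[
\Delta(\bn):=\Delta_1(\bn)\Delta_2(\bn)
=\frac1{\cl L_1\cl L_2}\sum_{q=\pi_1\pi_2}c_q(\bn).
\]
Clearly $\Delta(\mathbf 0)=1$.

Suppose that $0<|\bn|\ll X$ and $\pi\in\cl Q_j$. A punctured line in $U_\pi$
contributes $\N_k(\pi)-1$ to $c_\pi(\bn)$ if it is orthogonal to $\bn$, and $-1$
otherwise. Thus $c_\pi(\bn)\ll Q_j^{2g}$ in all cases, and $c_\pi(\bn)\ll Q_j^g$
if $\pi\nmid\bn$. Moreover $c_\pi(\bn)\ll1$ unless $\pi$ divides the non-zero
integer $N_{E/k}(\omega(n_2,-n_1))$, which happens for only $O(1)$ primes in
$\cl Q_j$. It follows that
\[
\Delta_j(\bn)\ll
\begin{cases}
Q_j^{-g}\log X,&\text{if $\pi\mid\bn$ for some $\pi\in\cl Q_j$,}\\
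Q_j^{-2g}\log X,&\text{otherwise.}
\end{cases}
\]
For any $J\subseteq\{1,2\}$, the first case occurs for all $j\in J$ for
$O(H^2\prod_{j\in J}Q_j^{-g})$ of our vectors $\bn$. Hence
\[
\sum_{0<|\bn|\ll X}|\Delta(\bn)|^2\ll H^2Q^{-3g}(\log X)^4
=H^{-1/18}(\log X)^4.
\]
Since $\frac1{100}-\frac1{36}<-\frac1{100}$, Cauchy's inequality and Lemma
\ref{l:L2} now give the following approximation.

\begin{lemma}\label{l:jut}
We have $r(\mathbf 0)=\sum_{\bn}r(\bn)\Delta(\bn)+O(H^{2-1/100})$.
\end{lemma}

\bigskip

It remains to estimate the sum in Lemma \ref{l:jut}. We divide $x$ and $y$ into
classes $x_0+m\fb^{-1}$ and $y_0+m\fb$. There are at most $m^{8g}$ pairs of
classes, and each pair determines both the value of $\psi_E(\beta xy)$ and whether
$x\in\fd\fb^{-1}$. Thus
\begin{equation}\label{classes}
\Big|\sum_\bn r(\bn)\Delta(\bn)\Big|\le\frac{m^{8g}}{\cl L_1\cl L_2}
\Big|\sum_q\sum_{\bu\in U_q}\Sigma(q,\bu)\Big|
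\end{equation}
for some $x_0\in\fb^{-1}$ and $y_0\in\fb$, where
\[
\Sigma(q,\bu)=\sum_{x\in x_0+m\fb^{-1}}\ \sum_{y\in y_0+m\fb}
\Phi\left(\frac xY,\frac y{Y'}\right)\psi_q\big(\tr(\omega(\bu)xy)\big).
\]
Choose $\bar q\in\fo$ with $q\bar q\equiv1\pmod m$. The classes of $x$ and $y$
modulo $mq$ are represented by $q\bar qx_0+mx_1$ and $q\bar qy_0+my_1$, with
$x_1\in\fb^{-1}/q\fb^{-1}$ and $y_1\in\fb/q\fb$. We apply Poisson summation in
each class, with dual variables $x'\in(\fb^{-1})^\vee$ and $y'\in\fb^\vee$. The
complete sum which arises is
\[
\sum_{x_1,y_1}\psi_q\big(\tr(m^2\omega(\bu)x_1y_1+x_1x'+y_1y')\big)
=\N_k(q)^4\,\psi_q\left(-\tr\Big(\frac{x'y'}{m^2\omega(\bu)}\Big)\right),
\]
as one sees by summing over $y_1$ first. The factor $-m^2$ can be absorbed into
$\bu$, and we obtain
\begin{equation}\label{dual}
\sum_{\bu\in U_q}\Sigma(q,\bu)=\frac{c_EH^4}{m^{8g}\N_k(q)^4}\sum_{x',y'}
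\widehat\Phi\left(\frac{Yx'}{mq},\frac{Y'y'}{mq}\right)
\psi_E\left(\frac{\bar q(x_0x'+y_0y')}{m}\right)C_q(x'y').
\end{equation}
Here $c_E$ is a constant depending only on $E$, and
\[
C_q(\xi)=\sum_{\bu\in U_q}\psi_q\big(\tr(\xi/\omega(\bu))\big).
\]
As before we have $C_{\pi_1\pi_2}=C_{\pi_1}C_{\pi_2}$, since the twists coming from
the Chinese remainder theorem can be absorbed into $\bu$. The products $\xi=x'y'$
lie in the fixed fractional ideal $\fz=(\fO^\vee)^2$.

Consider first the terms with $x'=0$, for which $C_q(0)=\#U_q$. We reverse the
Poisson summation in $y'$, and find that their sum is a multiple of
\[
\sum_{y\in q\bar qy_0+mq\fb}\ \int_{E_\infty}\Phi(x,y/Y')\dd x.
\]
Any non-zero $y$ here lies in $q\fb$, so that $|y|\gg Q$, while $Y'=o(Q)$. In view
of \eqref{axes} the sum is therefore zero for large $X$. Since $Y=o(Q)$, the terms
with $y'=0$ sum to zero for the same reason. The terms with $x'y'=0$ in the sum on
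the right of \eqref{dual} thus total $-\widehat\Phi(0,0)\#U_q$. Their contribution
to \eqref{classes} is $O(H^4Q^{-4g})=O(H^{3/2})$.

We turn to the terms with $\xi\ne0$. Let $\epsilon_0>0$ be small. With negligible
error we may restrict to $|x'|\le X^{\epsilon_0}mQ/Y$ and
$|y'|\le X^{\epsilon_0}mQ/Y'$. We then have
\[
|\xi|\le Z:=X^{2\epsilon_0-1}m^2Q^2=m^2X^{20/54+2\epsilon_0},
\]
and we note that $Q_1^2\le Z$ and $Z=o(Q_2)$. Each $\xi$ arises from
$O(X^{\epsilon_0})$ pairs $(x',y')$. This follows from the divisor bound for
ideals, since each relevant principal ideal has only $(\log X)^{O(1)}$ generators
of size at most $X$.

For $C_{\pi_2}(\xi)$ we use a pointwise estimate. The punctured line through
$\bu\in U_{\pi_2}$ contributes $\N_k(\pi_2)-1$ if
$\tr(\xi/\omega(\bu))\equiv0\pmod{\pi_2}$, and $-1$ otherwise. Over the algebraic
closure of $\fo/\pi_2\fo$ we may write
\[
\tr(\xi/\omega(\bu))=\sum_{j=1}^4\frac{a_j}{u_1-\theta_ju_2},
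\]
where the $\theta_j$ are distinct. Since $0<|\xi|=o(Q_2)$ we have
$\xi\notin\pi_2\fz$, and so the $a_j$ are not all zero. The numerator of this
rational function is therefore a non-zero binary cubic form, which vanishes on at
most three lines. Hence
\begin{equation}\label{Cp}
C_{\pi_2}(\xi)\ll Q_2^g.
\end{equation}

Our saving comes from the sum over $\pi_1$. Fix $\pi_2$, and fix the class of
$\pi_1$ modulo $m$, for which there are at most $m^g$ choices. The factor
involving $\psi_E$ in \eqref{dual} is then independent of $\pi_1$. Furthermore
\[
\N_k(\pi_1)^{-4}\,
\widehat\Phi\left(\frac{Yx'}{m\pi_1\pi_2},\frac{Y'y'}{m\pi_1\pi_2}\right)
=Q_1^{-4g}\,\Psi(\pi_1/Q_1),
\]
where, after inserting a fixed cut-off, $\Psi$ is smooth and supported in a fixed
compact subset of $k_\infty^\times$. Since $\widehat\Phi$ is a Schwartz function,
every derivative of $\Psi$ is bounded uniformly in $x',y'$ and $\pi_2$. Thus
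$\widehat\Psi(t)\ll(1+|t|)^{-g-1}$ with the same uniformity, and Fourier inversion
separates $\pi_1$ from $x'$ and $y'$. Using \eqref{Cp}, we conclude that the terms
with $\xi\ne0$ contribute
\begin{equation}\label{nearly}
\ll X^{2\epsilon_0}m^gH^4Q^{-7g}Q_2^{2g}\,
\max_{|a_\pi|\le1}\ \sum_{\xi\in\fz,\ |\xi|\le Z}
\Big|\sum_{\pi\in\cl Q_1}a_\pi C_\pi(\xi)\Big|
\end{equation}
to \eqref{classes}, where the coefficients $a_\pi$ are independent of $\xi$.

For $\pi\in\cl Q_1$ and $\bu\in U_\pi$, the function
$\xi\mapsto\psi_\pi(\tr(\xi/\omega(\bu)))$ is a non-trivial character of
$\fz/\pi\fz$. It therefore equals $\psi_E(\tau\xi)$ for some
$\tau\in\pi^{-1}\fz^\vee/\fz^\vee$. Distinct pairs $(\pi,\bu)$ give distinct
characters. The difference of two of the points $\tau$ lies in
$(\pi\pi')^{-1}\fz^\vee$ for some $\pi,\pi'\in\cl Q_1$, and so by \eqref{short}
these points are spaced $\gg Q_1^{-2}$ apart in $E_\infty/\fz^\vee$. There are
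$O(Q_1^{3g})$ of them. The dual form of the large sieve in $4g$ dimensions (Huxley
\cite[Theorem 1]{Hu}) now yields
\[
\sum_{\xi\in\fz,\ |\xi|\le Z}\Big|\sum_{\pi\in\cl Q_1}a_\pi C_\pi(\xi)\Big|^2
\ll(Z+Q_1^2)^{4g}Q_1^{3g}\ll Z^{4g}Q_1^{3g}.
\]
By Cauchy's inequality the maximum in \eqref{nearly} is $O(Z^{4g}Q_1^{3g/2})$.
Hence \eqref{nearly} is
\[
\ll H^{10\epsilon_0}m^{9g}Q^{3g}Q_1^{-g/2}
\ll H^{2+\frac1{18}-\frac1{12}+\frac9{1000}+10\epsilon_0}.
\]
This is $O(H^{2-1/100})$ if we take $\epsilon_0=10^{-4}$. We have now established
\eqref{goal}, and with it Lemma \ref{l:key}.

\section{Prime factors near the square root}\label{s:mid}

With the notation of Lemma \ref{l:fund}, we put
\begin{equation}\label{defeta}
\sigma=\frac1{2000\,s(gD+4g,1)},\qquad\eta=\frac{\sigma}{36g}.
\end{equation}
These constants depend only on $g$ and $D$. The aim of this section is to prove
the following bound.

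\begin{lemma}\label{l:mid}
Suppose that $[E:k]=4$. Let $\cl M$ be the set of $\bv$ for which $L(\bv)$ is
divisible by a prime ideal $\fP$ of $\fO$ with
$H^{2-\eta}\le\N\fP\le H^{2+\eta}$. If $X$ is large and $2\le z\le X^\eta$, then
\[
A(\cl M\cap\cl S(z))\le\tfrac14\cl N(z).
\]
\end{lemma}

Let $h_0:\RR\to[0,1]$ be smooth, supported in $[\frac12,4]$, and equal to $1$ on
$[1,2]$. Let $H^{2-\eta}\le T\le H^{2+\eta}$. We shall sift the set of pairs
$(\bv,\fx)$ with $\bv\in\Gamma_\fx$ and $\bv\equiv\bv_0\pmod M$, giving such a pair
the weight $w(\bv/X)h_0(\N\fx/T)$. We place the pair in $\cl A_p$ if
$p\mid\N\fx$, or if $p<z$ and $\bv\in\cl U_p$. The sifting limit will be
$z_1=X^\sigma\ge z$. Suppose that $\bv\in\cl S(z)$, and that $L(\bv)$ has a prime
factor $\fP$ with $T\le\N\fP\le2T$. The rational prime below $\fP$ is at least
$T^{1/4g}>z_1$. Hence the pair $(\bv,\fP)$ survives the sieve, and has weight
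$w(\bv/X)$.

Let $d\le X^{1/2000}$ be square-free, and let $N_d(T)$ be the weight of
$\cl A_d=\bigcap_{p\mid d}\cl A_p$. Membership of $\cl A_d$ depends only on $\bv$
modulo $d$ and on $\fx+d\fO$. By M\"obius inversion its characteristic function is
a linear combination of those of the conditions $\bv\in\cl C$, $\fx\subseteq\fd$,
as in Lemma \ref{l:key}. The absolute values of the coefficients sum to
$O(d^{3g})$. We apply that lemma with $h(u)=h_0(u)-h_0(2u)$, at each of the scales
$T,T/2,T/4,\dots$ in turn. After $O(\log X)$ steps we find that
\[
N_d(T)=N_d(T_0)+O(d^{3g}H^{2-1/100}\log X)
\]
for some $T_0$, independent of $d$, with $H^{2-1/100}\le T_0\le2H^{2-1/100}$. At
the scale $T_0$ we may use Lemma \ref{l:level} with $\ve=\frac1{200}$. This gives
\begin{equation}\label{Nd}
N_d(T)=\cl X\sum_\fx h_0(\N\fx/T_0)\mu_d(\fx)+O(d^{3g}H^{2-1/400}),
\end{equation}
where $\mu_d(\fx)=\mu(\{\bv\in\Gamma_\fx:(\bv,\fx)\in\cl A_d\})$.

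To evaluate the sum we use a complex variable $u$, and put
\[
Z_p(u)=\sum_{\N\fx\in\{1,p,p^2,\dots\}}\frac{\mu(\Gamma_\fx)}{\N\fx^u},\qquad
b_p=\begin{cases}1-\mu(\cl U_p),&\text{if }p<z,\\ 1,&\text{if }p\ge z.\end{cases}
\]
A pair lies outside $\cl A_p$ precisely when $\fx$ is coprime to $p$ and, if
$p<z$, we have $\bv\notin\cl U_p$. It follows that
\[
\sum_\fx\frac{\mu_d(\fx)}{\N\fx^u}
=\prod_{p\nmid d}Z_p(u)\prod_{p\mid d}(Z_p(u)-b_p)=\zeta_E(1+u)G_d(u),
\]
say, for $\Re u>0$. If $\N\fx=p^j$ with $j\ge2$, then \eqref{index} and
\eqref{dens} show that
\[
\mu(\Gamma_\fx)\ll\min\{p^{-2},p^{-j/4}\}\le p^{-3/2-j/16}.
\]
There are at most $(j+1)^{4g}$ such ideals. Hence
\[
Z_p(u)=1+a_pp^{-1-u}+O(p^{-3/2})
\]
for $\Re u\ge-\frac1{20}$, where $a_p\le4g$ is the number of ideals of norm $p$.
The Euler product for $G_d(u)$ therefore converges absolutely in this half-plane,
and is $O(d)$ there. Moreover $G_d(0)=\gamma(d)G_1(0)$, where $\gamma$ is
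multiplicative and
\[
\gamma(p)=1-\frac{b_p}{Z_p(0)}\le\frac{gD+4g}{p}+O(p^{-3/2}).
\]
Thus $\gamma$ meets the conditions of Lemma \ref{l:fund} with $B=gD+4g$, and with
a constant $C$ independent of $z$ and $X$.

We apply Mellin inversion in \eqref{Nd} and move the contour to
$\Re u=-\frac1{20}$. If $\rho_E$ is the residue of $\zeta_E$ at $1$, the outcome is
\[
N_d(T)=\gamma(d)\cl Y+O(d^{3g}H^{2-1/400}),\qquad
\cl Y=\cl X\rho_EG_1(0)\int_0^\infty h_0(t)\frac{\dd t}{t}.
\]
The error terms sum to $O(H^{2-1/2000})$ over $d\le X^{1/2000}$. By Lemma
\ref{l:fund} and our choice of $\sigma$, the surviving pairs have weight at most
\[
2\cl Y\prod_{p<z_1}\frac{b_p}{Z_p(0)}+O(H^{2-1/2000}).
\]
Mertens' theorem for $E$ (see Rosen \cite{Ro}) shows that
\[
\rho_EG_1(0)\prod_{p<z_1}Z_p(0)^{-1}
\sim\rho_E\prod_{\N\fP<z_1}\left(1-\frac1{\N\fP}\right)
\sim\frac{e^{-\gamma_0}}{\log z_1},
\]
where $\gamma_0$ is Euler's constant. We also have
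$\cl X\prod_{p<z_1}b_p=\cl N(z)$ and $2e^{-\gamma_0}\log8<3$. In view of
\eqref{defN}, the surviving pairs therefore have weight at most
$3\cl N(z)/(\sigma\log X)$, once $X$ is large.

Finally, the range $[H^{2-\eta},H^{2+\eta}]$ can be covered by at most
$3g\eta\log X$ intervals $[T,2T]$. Since $9g\eta/\sigma=\frac14$, this proves
Lemma \ref{l:mid}.

\section{Estimation of the sifted sum}\label{s:end}

We can now prove Theorem \ref{t:sieve}. With $\eta$ as in \eqref{defeta}, we choose
\[
\ve=\frac{\eta}{300D},\qquad s=s(gD,\ve),\qquad z=X^{\ve/(10s)},\qquad
\kappa_0=\frac{\eta}{60D\log(20gs/\ve)}.
\]
Thus $\ve$ and $\kappa_0$ depend only on $g$ and $D$. For a function $f$ on $\fo^2$
we write
\[
\langle f\rangle=\frac1{\cl N(z)}
\sum_{\substack{\bv\in\cl S(z)\\ \bv\equiv\bv_0\ (\mathrm{mod}\ M)}}
w(\bv/X)f(\bv),
\]
and we identify sets with their characteristic functions.

We index the distinct irreducible factors of $F$ by $i$. Let $L_i$ and $E_i$ be the
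associated linear forms and fields, and put $d_i=[E_i:k]$ and $e_i=\min\{d_i,2\}$.
We shall say that a prime ideal $\fP$ of $E_i$ is \emph{large} if
$\N\fP>H^{e_i-\ve}$. We call it \emph{medium} if it is not large and lies above a
prime $p\ge z$. Let $\cl B_i$ be the set of $\bv$ for which $L_i(\bv)$ has a large
prime factor, and let $\cl E_i$ be the set for which it has a medium prime factor
lying above an element of $\cl P$.

Every prime dividing $F(\bv)$ lies below a prime dividing some $L_i(\bv)$. Thus the
conditions on prime factors in the theorem hold for every $\bv\in\cl S(z)$ that
belongs to none of the sets $\cl B_i$ and $\cl E_i$. Moreover $\cl N(z)$ is at
least of the order of the lower bound in the theorem, since $z^g\le X$. It
therefore suffices to prove that
\begin{equation}\label{final}
\Big\langle\fo^2\setminus\bigcup_i(\cl B_i\cup\cl E_i)\Big\rangle\ge\frac\eta{10}
\end{equation}
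for large $X$.

Let $\cl T_i$ be the set of medium primes of $E_i$ whose norm is a rational prime.
We apply Lemma \ref{l:fund}, with the sets $\cl U_p$, both to $\fo^2$ and to each
$\Gamma_\fP$ with $\fP\in\cl T_i$. By \eqref{dens} this gives
\begin{equation}\label{means}
|\langle1\rangle-1|\le\ve+R_1,\qquad
\left|\langle\Gamma_\fP\rangle-\frac1{\N\fP}\right|\le\frac{\ve}{\N\fP}+R_\fP,
\end{equation}
for certain non-negative remainders. To estimate them we split
$\bigcap_{p\mid d}\cl U_p$ into at most $d^{2g}$ residue classes, for each
$d\le z^s=X^{\ve/10}$, and use Lemma \ref{l:level}. We find that
\[
R_1+\sum_{\fP\in\cl T_i}R_\fP
\ll\frac{H^{3\ve/10}\cdot H^{2-\ve/2}}{\cl N(z)}=o(1).
\]
By \eqref{dens} and Lemma \ref{l:level}, the medium primes outside $\cl T_i$
satisfy
\[
\sum_\fP\langle\Gamma_\fP\rangle
\ll\frac{H^2z^{-1}+H^{2-\ve/2}}{\cl N(z)}=o(1).
\]
There are at most $d_i$ primes of $E_i$ above each $\fp$, and $\sum_id_i\le D$.
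Partial summation and our hypothesis on $\cl P$ therefore yield
\begin{equation}\label{boundE}
\sum_i\langle\cl E_i\rangle
\le2D\sum_{\substack{\fp\in\cl P\\ z\le\N\fp\le H^2}}\frac1{\N\fp}+o(1)
\le2D\kappa_0\log\left(\frac{\log H^2}{\log z}\right)+o(1)
=\frac\eta{30}+o(1).
\end{equation}

For the large primes we use Chebyshev's device. Put
\[
\Lambda_i(\bv)=\frac1{\log H}
\sum_{\substack{\fP\in\cl T_i\\ \fP\mid L_i(\bv)}}\log\N\fP.
\]
It follows from \eqref{means} and the prime ideal theorem that
\begin{equation}\label{cheb}
\langle\Lambda_i\rangle\ge(1-\ve)\left(e_i-\ve-\frac\ve{10}\right)+o(1)
\ge e_i-4\ve.
\end{equation}
On the other hand we have $0<\N_{E_i}(L_i(\bv))\ll H^{d_i}$ whenever
$w(\bv/X)\ne0$. Thus $\Lambda_i(\bv)\le d_i+o(1)$, and a large prime factor $\fP$
of $L_i(\bv)$ lowers this bound by $\log\N\fP/\log H$.

If $d_i\le2$ we have $e_i=d_i$, and hence
$\Lambda_i\le d_i-(d_i-\ve)1_{\cl B_i}+o(1)$. Comparing this with \eqref{cheb}, we
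obtain $(d_i-\ve)\langle\cl B_i\rangle\le(d_i+4)\ve+o(1)$, so that
\begin{equation}\label{boundB}
\langle\cl B_i\rangle\le6\ve,\qquad(d_i\le2).
\end{equation}
If $F$ has no factor of degree greater than $2$, then \eqref{final} follows at once
from \eqref{means}, \eqref{boundE} and \eqref{boundB}.

Otherwise there is exactly one such factor, to which we give the index $0$. Let
$\cl G$ be the complement of $\cl B_0$. Let $\cl M$ be the set in Lemma
\ref{l:mid} if $d_0=4$, and let it be empty if $d_0=3$. We claim that
\begin{equation}\label{point}
\Lambda_0\le2-\eta+2\eta\cdot1_{\cl M}+3\cdot1_{\cl G}+o(1)
\end{equation}
whenever $w(\bv/X)\ne0$. On $\cl G$ this holds because $\Lambda_0\le4+o(1)$. On
$\cl B_0$ we have $\Lambda_0\le d_0-2+\ve+o(1)$, which is enough if $d_0=3$ or if
$\bv\in\cl M$. In the remaining case $d_0=4$, and the large prime factor has norm
exceeding $H^{2+\eta}$, so that $\Lambda_0\le2-\eta+o(1)$. This proves the claim.

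We average \eqref{point}, using \eqref{means}, \eqref{cheb} and Lemma \ref{l:mid}.
This produces
\[
2-4\ve\le(2-\eta)(1+\ve)+\frac\eta2+3\langle\cl G\rangle+o(1),
\]
whence $\langle\cl G\rangle\ge\eta/6-3\ve$ for large $X$. In view of
\eqref{boundE} and \eqref{boundB}, the left-hand side of \eqref{final} is at least
\[
\frac\eta6-3\ve-6D\ve-\frac\eta{30}+o(1)
\ge\left(\frac16-\frac3{100}-\frac1{30}\right)\eta+o(1)>\frac\eta{10}.
\]
This establishes \eqref{final}, and Theorem \ref{t:sieve} is proved.

\end{document}
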